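# Borel summability for the Anderson model at weak disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the continuous Anderson model with a Gaussian potential in dimension $d\le3$, in infinite volume and at real positive energy. For a class of analytic covariances containing $e^{-x^2}$, the self-energy near the energy shell and the density of states are recovered exactly from perturbation theory by lateral Borel summation. For smooth covariances, including compactly supported ones, the series are asymptotic to all orders on the real axis. The proof combines the Ward identity of dilations with a representation of complex covariances by random potentials whose imaginary part is bounded above.

## 1. Introduction

The continuous Anderson model is the operator
$$H=-\Delta+\lambda V\quad\text{on }L^2(\mathbb R^d),\tag1$$
where $V$ is a centered Gaussian field with covariance $\xi(x)=\int\hat\xi(k)e^{ik\cdot x}dk$. Throughout, $d\le3$, $g=\lambda^2$, and $z=E+i\sigma$ with $E>0$.

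For $\sigma>0$ the mean Green's function $\bar G(z)=\mathbb E(H-z)^{-1}$ is a Fourier multiplier. It defines the self-energy $\Sigma$ and the density of states $\rho$:
$$\bar G(p,z)=\frac1{p^2-z-\Sigma(p,z)},\tag2$$
$$\rho(E)=\lim_{\sigma\downarrow0}\frac1\pi\int\operatorname{Im}\bar G(p,z)\frac{dp}{(2\pi)^d}.\tag3$$
The usual first approximation is the self-consistent Born propagator
$$C(p)=\frac1{p^2-z-\Sigma_B(p)},\qquad\Sigma_B(p)=g\int\hat\xi(p-k)C(k)\,dk.\tag4$$

Building on [2], Magnen, Poirot and Rivasseau [1] treated a two-dimensional torus of side $\lambda^{-2-\varepsilon}$. They showed that for some $\nu>0$
$$\|\bar G-C\|\le O(1)\Big(\frac{\lambda^{2+\nu}}\sigma\Big)^3\frac1\sigma,\qquad\sigma\le\lambda^2.\tag5$$
As $\|C\|$ has order $\lambda^{-2}$, this is informative slightly below $\sigma=\lambda^2$. They observed that their development can be iterated to all orders, and they left the real axis open.

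Later work went beyond the kinetic scale in the continuum [3, 4] and on the lattice [5], where $\sigma=\lambda^{2+\kappa}$ with $\kappa<2/13$ is reached for $d=2$. For lattice models, the preprints [6] report absolutely continuous spectrum for $d\ge3$ and pure point spectrum for $d=2$, and [7] proves a nearly optimal local law on tori for $d\ge3$. Equation (4) is analyzed in [8]. Two works are closer to our method. Duerinckx and Shirley [9] use Mourre theory on the Gaussian space to obtain approximate resonances on the kinetic time scale. Hasler and Koberstein [10] use complex dilation to control individual expansion coefficients for Poisson potentials. To our knowledge, summability of the series inside the spectrum has not been proved before.

We prove it here at $\sigma=0$, for analytic covariances. For the covariances of [1] with $\int\xi>0$, we obtain an expansion to all orders at $\sigma=0$ and a much stronger, infinite volume form of (5).

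Several ingredients are borrowed:

- complex dilation [11], and its Taylor truncation when analyticity fails [12];
- scaling as a way to enlarge a sector in the coupling constant [13, 14];
- complex translation of the potential [2];
- positive representations of complex weights [15];
- exponential weights [16], and the faster decay of irreducible kernels [17].

Section 2 states the probabilistic tool and Section 3 the theorems. Section 4 explains the mechanism informally, and Section 5 contains the proofs.

## 2. Complex covariances and absorbing potentials

Our standing hypothesis is the following.

**(H)** $\xi=u*u$, where $u$ is real, even and smooth, $\int u>0$, and for some $a>0$ every derivative of $u$ is $O(e^{-a|x|})$.

For a complex kernel we set
$$\|\kappa\|=\max_{|\alpha|\le2d+1}\ \sup_{x,y}\ e^{a|x-y|/2}\,|\partial^\alpha\kappa(x,y)|.\tag6$$
An even function $\kappa$ is identified with the kernel $\kappa(x-y)$. We fix $0<\mu\le a/8$ such that
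$$\int|u(y)|\,(e^{4\mu|y|}-1)\,dy\le\tfrac12\int u.\tag7$$

An *$(A,\varepsilon)$-realization* of a symmetric kernel $\kappa$ is a family of independent complex random functions $W_j$, $j\in\mathbb Z^d$, with three properties:

1. $(\mathbb E|W_j(x)|^n)^{1/n}\le A\sqrt n\,e^{-\mu|x-j|}$ for all $n\ge1$.
2. $\operatorname{Im}W_j(x)\le\varepsilon e^{-\mu|x-j|}$ almost surely.
3. The moments $\mathbb E[W(x_1)\cdots W(x_n)]$ of $W=\sum_jW_j$ are given by Wick's rule with covariance $\kappa$.

No complex conjugates occur in the third property, so $W$ need not be Gaussian. Adding independent realizations shows that the realizable kernels form a convex cone.

**Lemma 1** (Almost real covariances). *There are $\delta_0,A,K>0$ such that every symmetric $\kappa$ with $\|\kappa-\xi\|\le\delta\le\delta_0$ has an $(A,K\delta)$-realization.*

**Lemma 2** (Stable covariances). *Let $\eta$ be an even function, all of whose derivatives are $O(e^{-2a|x|/3})$. Suppose that $\sum_{i,l}s_is_l\operatorname{Re}\eta(x_i-x_l)\ge0$ for all finite families of points $x_i$ and numbers $s_i\ge0$. Then for any $r>0$, every symmetric $\kappa$ with $\|\kappa-\eta-r\xi\|\le r\delta_0/2$ is realizable.*

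## 3. Results

Let $G_0=(p^2-z)^{-1}$. Let $h$ be holomorphic and bounded in a region $|\operatorname{Im}p|<c(1+|\operatorname{Re}p|)$, and put
$$M_h(z)=\int h(p)\,[\bar G(p,z)-G_0(p,z)]\,dp.\tag8$$
The choice $h=e^{ip\cdot x-sp^2}$ with $s>0$ gives the kernel of $\bar G-G_0$, smeared over an arbitrarily short distance. The choice $h=1$ gives
$$\rho=\rho_0+\pi^{-1}(2\pi)^{-d}\operatorname{Im}M_1(E+i0),$$
where $\rho_0$ is the free density of states. Values at $\sigma=0$ always mean boundary values. Their existence is part of Theorem 2.

For summability we need a second hypothesis.

**(A)** The map $s\mapsto\xi(e^s\cdot)$ extends holomorphically near $s=0$ for the norm (6). Moreover $x\cdot\nabla\xi\le0$ and $k\cdot\nabla\hat\xi\le0$.

It holds for $\xi=e^{-x^2}$, and whenever $u$ is a finite positive combination of centered Gaussians.

**Theorem 1** (Borel summability). *Assume (H) and (A), and let $E>0$, $0\le\sigma\le1$. Let $F(g)$ be either $M_h(z)$, or $\Sigma(p,z)$ with*
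$$p^2<9\,(1-d^2/16)\,E.\tag9$$
*Let $F_ng^n$ be the sum of its Feynman graphs of order $n$. For every sufficiently small $\varphi>0$, $F$ extends holomorphically to a sector of positive radius, with bisector $\arg g=-\varphi$ and opening larger than $\pi$. In this sector*
$$\Big|F(g)-\sum_{n<N}F_ng^n\Big|\le K^{N+1}N!\,|g|^N\qquad\text{for all }N.\tag{10}$$
*The series $\mathcal B(\zeta)=\sum_nF_n\zeta^n/n!$ converges near $0$ and continues analytically along the bisector, and for small $g>0$*
$$F(g)=\frac1g\int_0^{e^{-i\varphi}\infty}e^{-\zeta/g}\,\mathcal B(\zeta)\,d\zeta.\tag{11}$$
*The constants are uniform in $\sigma$ and locally uniform in $(p,E)$.*

For every $d\le3$, the range (9) contains the ball $|p|\le\frac32\sqrt E$, hence the energy shell.

**Theorem 2** (Smooth covariances). *Assume (H) only. Let $I\subset(0,\infty)$ and $\mathcal S\subset\{(p,E):p^2<9E\}$ be compact. There is $\lambda_0>0$ such that the following hold uniformly for $\lambda\le\lambda_0$ and $0<\sigma\le1$.*

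*(a) Every derivative of $\Sigma$ in $(p,z,g)$ is bounded for $(p,E)\in\mathcal S$. Every derivative of $M_h$ in $(z,g)$ is bounded for $E\in I$. Hence both extend smoothly to $\sigma=0$, where their perturbation series are asymptotic to all orders.*

*(b) For $E\in I$,*
$$|\bar G(p,z)-C(p)|\le\frac{K\lambda^4}{(|p^2-E|+\sigma+\lambda^2)^2}\qquad\text{if }|p|\le2\sqrt E,\tag{12}$$
$$\|\bar G(z)-C\|\le K\,(1+\lambda^3/\sigma).\tag{13}$$

Bound (13) implies the infinite volume version of (5) with $\nu=2/3$. Near the shell, (12) gives a relative error $O(\lambda^2)$ down to the real axis. Under (A) we can choose $N\simeq1/(Kg)$ in (10). With the lower bound (31) below, this gives
$$\bar G(p,E+i0)=\Big(p^2-E-\sum_{n<N}g^n\Sigma_n(p,E+i0)\Big)^{-1}+O(e^{-c/\lambda^2}),\qquad|p|\le\tfrac32\sqrt E.\tag{14}$$

The results have three limits. At $\sigma=0$, momenta $|p|\ge3\sqrt E$ are controlled only through the averages (8). Hypothesis (A) excludes compactly supported covariances. Finally, we do not claim that $\varphi=0$ is allowed in (11).

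## 4. Heuristic presentation

This section is not used in the proofs.

Every graph of $\bar G$ contains only retarded propagators. A dilation by $e^{i\theta}$ replaces $z$ by $e^{2i\theta}z$, so all propagators acquire a mass of order $\theta$, which may be far larger than $\lambda^2$. In exchange the covariance becomes complex. A Gaussian field with such a covariance has an unbounded imaginary part, and its large values would destroy the mass.

However, the graphs only see holomorphic moments. We may replace the Gaussian field by the realization of Lemma 1, which amplifies waves at a rate at most $O(\lambda\theta)$. The mass then wins in every configuration and for every small $\theta$, so no large field expansion is needed. Uniformity in $\theta$ also allows us to replace the dilated covariance by a Taylor polynomial when $\xi$ is merely smooth.

The external momentum becomes $e^{i\theta}p$, which costs an exponential weight of slope $|p|\sin\theta$. One propagator decays at rate $\sqrt E\sin\theta$. In a self-energy graph, essentially three propagators cross any plane separating the endpoints. This explains the condition $|p|<3\sqrt E$.

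Summability comes from counting angles. Stability of the quartic interaction allows a sector of opening $\pi$ in $g$. After dilation, its phase varies by $d\theta$ between concentrated and spread out configurations, and this amount is lost. But the time contour can now turn through an angle $2\theta$. Since $g$ always multiplies the square of the time, we gain $4\theta$. The opening becomes $\pi+(4-d)\theta$, which exceeds $\pi$ when $d\le3$.

## 5. Proofs

### 5.1 Notations

The letters $K$ and $c$ denote positive constants that may change from line to line. We write $D=x\cdot\nabla$. On a probability space, $P=\mathbb E$ is the projection on constants and $Q=1-P$. We fix $\omega\in C_0^\infty$ with $\omega\ge0$ and $\sum_j\omega(x-j)^2=1$. The symbol $\langle\cdot\rangle_\zeta$ is the average over $|\zeta|=1$. Finally, $\varrho$ ranges over finite complex combinations of point masses, and $\kappa(\varrho,\varrho)=\iint\kappa\,d\varrho\,d\varrho$.

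### 5.2 Making a complex measure positive

Fix a continuous $f>0$. For a bounded continuous complex function $w$, put
$$\mathsf e_w(\varrho)=e^{-i\varrho(fw)}.$$
A *mixture* is a functional $\int\mathsf e_w\,d\nu(w)$, where the complex measure $\nu$ has Gaussian tails: $\int e^{c\|w\|_\infty^2}d|\nu|<\infty$. Its value at $\varrho=0$ is the total mass of $\nu$. We write $\Psi\succeq\Psi'$ when $\Psi-\Psi'$ is a mixture with a positive measure.

Let $U(\zeta)=\mathsf e_{v+\zeta y}$, $0\le r<1$ and $|\gamma|=1$. Expansion in powers of $\zeta$ gives
$$\gamma\,[U(r)-U(0)]=\Big\langle U(\zeta)\ 2\operatorname{Re}\frac{\gamma r\bar\zeta}{1-r\bar\zeta}\Big\rangle_\zeta.\tag{15}$$
Put $\varkappa=(1+r)/(1-r)$. The real kernel in (15) is at least $1-\varkappa$, and it is at least $\varkappa^{-1}-1$ when $\gamma=1$. We obtain the Harnack type inequalities
$$\gamma\,[U(r)-U(0)]\succeq-(\varkappa-1)U(0),\qquad\varkappa U(0)\succeq U(r)\succeq\varkappa^{-1}U(0).\tag{16}$$
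The positive measures are carried by the circle $v+\zeta y$.

**Lemma 3.** *Let $\Psi=\int\mathsf e_wd\nu$ be a mixture with $\Psi(0)=0$. Given $w_0$ and $R>0$, set*
$$\Lambda=\int\big(e^{3\|w-w_0\|_\infty/R}-1\big)\,d|\nu|(w).$$
*Then $\Psi+\Lambda\mathsf e_{w_0}\succeq0$. The positive measure is carried by functions within distance $R$ of the segments $[w_0,w]$. Its tail bound depends only on that of $\nu$, on $\|w_0\|_\infty$ and on $R$.*

**Proof.** Fix $w$. Choose $n$ with $r=\|w-w_0\|_\infty/(nR)\le\frac12$, and put $w_l=w_0+\frac ln(w-w_0)$. Apply (16) with $v=w_l$ and $y$ of norm $R$ in the direction of $w-w_0$. This gives $\varkappa^l\mathsf e_{w_0}\succeq\mathsf e_{w_l}$, and then
$$\gamma(\mathsf e_w-\mathsf e_{w_0})\succeq-(\varkappa-1)\sum_{l<n}\mathsf e_{w_l}\succeq-(\varkappa^n-1)\,\mathsf e_{w_0}.$$
Since $\varkappa\le e^{3r}$, we may replace $\varkappa^n$ by $e^{3\|w-w_0\|_\infty/R}$. The resulting positive measure has mass $e^{3\|w-w_0\|_\infty/R}-1$. It lives on functions of norm at most $\|w\|_\infty+\|w_0\|_\infty+R$. Integrate against $|\nu|$ with $\gamma=d\nu/d|\nu|$, and use $\int d\nu=0$. ∎

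### 5.3 Almost real covariances: proof of Lemma 1

*A positive mode in each cell.* Put
$$\chi_j(x)=e^{-2\mu|x-j|}\Big/\sum_le^{-2\mu|x-l|}.$$
Then $\sum_j\chi_j=1$, $\int\chi_j=1$, and $\log\chi_j$ is $4\mu$-Lipschitz. Take independent white noises $\mathcal W_j$ and set $V_j=u*(\chi_j^{1/2}\mathcal W_j)$. The covariances $\xi_j$ of these fields add up to $\xi$, and $\xi_j(x,x)\le K\chi_j(x)$.

The variable $X_j=\mathcal W_j(\chi_j^{1/2})$ is a standard Gaussian, and $\mathbb E[V_jX_j]=u*\chi_j=:f_j$. So the real field $V_j'=V_j-X_jf_j$ has covariance $\xi_j-f_j\otimes f_j$. By (7) and (H),
$$c\chi_j\le f_j\le K\chi_j,\qquad|\partial^\alpha f_j|\le K_\alpha f_j.$$

Let $\eta_j(x,y)=\omega(x-j)^2(\kappa-\xi)(x,y)$. It is enough to construct random functions $w_j$, with uniform Gaussian tails and $\operatorname{Im}w_j\le K\delta$, such that
$$\mathbb E\,e^{-i\varrho(f_jw_j)}=\exp\big[-\tfrac12\varrho(f_j)^2-\tfrac12\eta_j(\varrho,\varrho)\big].\tag{17}$$
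Indeed, take them independent of each other and of the noises, and set $W_j=V_j'+f_jw_j$. The first two properties of a realization are clear. Wick's rule holds for finite sums of the $W_j$, and these sums converge in every $L^n$.

*The correction is a small absorbing mixture.* Fix $j$, take $f=f_j$, and put $s=\varrho(f)$. Write the right side of (17) as $e^{-s^2/2}+\Psi$, so that $\Psi(0)=0$.

The derivatives of $\eta_j/(f\otimes f)$ up to order $2d+1$ have $L^1(\mathbb R^{2d})$ norm at most $K\delta$. With $\phi_k(x)=e^{ik\cdot x}$, Fourier inversion gives
$$\eta_j(\varrho,\varrho)=\int\varrho(f\phi_k)\,\varrho(f\phi_{k'})\,d\nu_j(k,k'),\qquad|\nu_j|(\mathbb R^{2d})\le K\delta.$$
Expand $\Psi$ in powers of $\eta_j$. In the term of order $n\ge1$, insert
$$\varrho(f\phi_k)=2i\sqrt n\,\big\langle\bar\zeta\,\mathsf e_{\zeta\phi_k/(2\sqrt n)}\big\rangle_\zeta,\qquad e^{-s^2/2}=\mathbb E\big[e^{2i\sqrt nX+2n}\,\mathsf e_{X-2i\sqrt n}\big],$$
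where $X$ is a standard Gaussian. This term becomes a mixture of the functions
$$w=X-2i\sqrt n+\frac1{2\sqrt n}\sum_{l=1}^{2n}\zeta_l\phi_{k_l}.$$
They satisfy $\operatorname{Im}w\le-1$ and $\|w\|_\infty\le|X|+3\sqrt n$. The total variation is at most
$$(K\delta)^n(4n)^ne^{2n}/n!\le(K'\delta)^n.$$
For small $\delta_0$ we can sum over $n$. Thus $\Psi=\int\mathsf e_wd\nu$, where $\nu$ is carried by $\operatorname{Im}w\le-1$ and $\int e^{\|w\|_\infty^2/8}d|\nu|\le K\delta$.

*Positivity.* For $|X|\le1$, Lemma 3 with $w_0=X-i$ and $R=1$ gives
$$\Psi+K_1\delta\,\mathsf e_{X-i}\succeq0,$$
with a measure carried by $\operatorname{Im}w\le0$.

For any real $X$ and $0<\varepsilon\le1$, apply (16) with $v=X-i$, $y=i(1+\varepsilon)$ and $r=1/(1+\varepsilon)$. We get $\mathsf e_X\succeq\frac\varepsilon3\mathsf e_{X-i}$, with a measure carried by $\operatorname{Im}w\le\varepsilon$ and $|w|\le|X|+3$.

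Let $p_0=\mathbb P(|X|\le1)$ and $\varepsilon=3K_1\delta/p_0$. Combining the two inequalities,
$$e^{-s^2/2}+\Psi=\mathbb E\big[\mathsf e_X+p_0^{-1}1_{|X|\le1}\Psi\big]\succeq0.$$
The positive measure has mass one. It is the required law of $w_j$. ∎

### 5.4 Stable covariances: proof of Lemma 2

We show that $\eta$ is a limit of realizable kernels $\eta'$. This suffices: if $\|\eta'-\eta\|\le r\delta_0/2$, Lemma 1 applies to $(\kappa-\eta')/r$.

*Reduction to finitely many variables.* For an integer $L$, consider the block
$$\omega(x/L)\,\eta(x-y)\,\omega(y/L).$$
The sum of its translates by $L\mathbb Z^d$ differs from $\eta$ by $O(1/L)$ in the norm (6). Fix $L$ large.

Convolve the block in both variables with a narrow nonnegative mollifier, and replace the integrals by Riemann sums. This approximates it in $C^{2d+1}$, with supports in a fixed compact set, by
$$2\sum_{i,l=1}^n\mathfrak q_{il}\,v_i(x)v_l(y),\qquad0\le v_i\in C_0^\infty.$$
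By hypothesis, the quadratic form $\mathfrak q$ has nonnegative real part on $\mathbb R_+^n$. Adding a small multiple of the identity makes this real part positive on $\mathbb R_+^n\setminus\{0\}$. It remains to realize one such block. Independent translates, attached to the sites of $L\mathbb Z^d$, then realize the sum.

*A complex mixture.* Let $y_-$ have components $\max(-y_i,0)$. By compactness of the unit sphere, there is $B>0$ such that
$$\operatorname{Re}\mathfrak q(y)+B|y_-|^2\ge c|y|^2\qquad\text{on }\mathbb R^n.$$
For $B'>0$ and $s\in\mathbb C^n$,
$$e^{-\mathfrak q(s)}=\Big(\frac{B'}\pi\Big)^{n/2}\int_{\mathbb R^n}e^{-By_-\cdot s}\,h_y(s)\,dy,\qquad h_y(s)=e^{-\mathfrak q(s)-B'(s-y)^2+By_-\cdot s}.$$
For large $B'$ write $h_y(s)=\int e^{-ik\cdot s}\tilde h_y(k)\,dk$. With $b_y=By_--2\mathfrak qy$, Gaussian integration gives
$$|\tilde h_y(k)|\le K\exp\Big(-c|y|^2+\tfrac14\operatorname{Re}\big[(b_y+ik)\cdot(B'+\mathfrak q)^{-1}(b_y+ik)\big]\Big).$$
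We have $|b_y|\le K|y|$ independently of $B'$. For $B'$ large, the right side is therefore at most $Ke^{-c'(|y|^2+|k|^2)}$.

Now put $s_i=\varrho(v_i)$ and $f=e^{-\mu|x|}$. We have written $e^{-\mathfrak q(s)}$ as a mixture of the functions
$$w=f^{-1}\sum_i(k-iBy_-)_i\,v_i,$$
all of which satisfy $\operatorname{Im}w\le0$.

*Positivity.* Apply Lemma 3 to $\Psi=e^{-\mathfrak q(s)}-\mathsf e_0$ with $w_0=0$. By dominated convergence, $\Lambda\le1$ for large $R$. Hence $e^{-\mathfrak q(s)}\succeq0$. The measure is a probability with Gaussian tails, carried by $\operatorname{Im}w\le R$. The random function $fw$ realizes the block. ∎

### 5.5 The graph expansion and its Ward identity

We use the standard fibration of a stationary operator, for which see [9]. Let $\mathsf P$ generate translations on $L^2(\Omega)$, write $V=V(0)$, and set
$$H(p)=(p+\mathsf P)^2+\lambda V.$$
Then $\bar G(p,z)=\langle1,(H(p)-z)^{-1}1\rangle$.

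The kinetic term preserves each Wiener chaos, while $V$ connects the $n$-th chaos to its neighbors with norm $O(\sqrt n)$. Thus $H(p)$ and $QH(p)Q$ are essentially self-adjoint on finite sums of chaoses in the kinetic domain, and their Dyson series converge there. The Schur complement and resolvent formulas give (2) and $\bar G=G_0+G_0^2T$, with
$$\Sigma=g\langle V,(QH(p)Q-z)^{-1}V\rangle,\qquad T=g\langle V,(H(p)-z)^{-1}V\rangle.\tag{18}$$

Consider a pairing of $\{1,\dots,2n\}$, with a momentum $k_e$ for each pair $e$. Let $k^{(l)}$ be the sum of the momenta of the pairs straddling the gap between $l$ and $l+1$. The pairing is *irreducible* if every gap is straddled. For an even function $\kappa$, define
$$\Pi_\ell(t,q,\kappa)=\sum_{n\ge1}(-t^2)^{n-1}\sum_{\text{pairings}}\int\prod_e\hat\kappa(k_e)\,dk_e\int ds\ \exp\Big(-it\sum_{l=1}^{2n-1}s_l\,(q+k^{(l)})^2\Big).\tag{19}$$
Here $s$ runs over the simplex $s_l\ge0$, $\sum s_l=1$, of volume $1/(2n-2)!$. For $\ell=1$ we keep all pairings, and for $\ell=3$ only the irreducible ones.

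Write $S_1=T$ and $S_3=\Sigma$. The Dyson series and Wick's rule yield
$$S_\ell(p,z)=i\int_0^\infty e^{izt}\,\Pi_\ell(t,p,g\xi)\,dt,\qquad\sigma>0.\tag{20}$$

For $0<\beta<\pi/2$ and real $k,v$, we have $\operatorname{Im}[e^{-i\beta}(k+iv)^2]\le v^2/\sin\beta$. Counting the $(2n-1)!!$ pairings gives, for $\tau>0$,
$$|\Pi_\ell(e^{-i\beta}\tau,q,\kappa)|\le\|\hat\kappa\|_1\exp\Big(2\|\hat\kappa\|_1\tau^2+\frac{\tau|\operatorname{Im}q|^2}{\sin\beta}\Big).\tag{21}$$
Also $\|\hat\kappa\|_1\le K\|\kappa\|$. So $\Pi_\ell$ is holomorphic in $t$ in this quadrant, and entire in $q$ and $\kappa$.

A change of variables in (19) shows that, for real $s$,
$$\Pi_\ell\big(e^{-2s}t,\ e^sq,\ e^{4s}\kappa(e^s\cdot)\big)=e^{4s}\,\Pi_\ell(t,q,\kappa).$$
If $\kappa$ and $D\kappa$ have finite norm, differentiation at $s=0$ gives the Ward identity
$$q\cdot\nabla_q\Pi_\ell+d_\kappa\Pi_\ell\,[(4+D)\kappa]=(4+2t\partial_t)\,\Pi_\ell.\tag{22}$$

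### 5.6 Bound on the sum of all graphs

The next lemma replaces the term in $\tau^2$ of (21) by a term linear in $\tau$.

**Lemma 4.** *Let $\kappa$ be an even function of finite norm with an $(A,\varepsilon)$-realization. Let $0<\beta<\pi/2$ and $|\operatorname{Im}q|=\ell m$ with $m\le\mu/4$. Then*
$$|\Pi_\ell(e^{-i\beta}\tau,q,\lambda^2e^{2i\beta}\kappa)|\le KA^2\lambda^2\exp\Big(\tau\Big[\frac{m^2}{\sin\beta}+K\lambda(\varepsilon+Am)\Big]\Big),\tag{23}$$
*where $K$ depends only on $d$ and $\mu$.*

**Proof.** We treat $\ell=3$ first.

*Truncation.* Keep only the $W_j$ with $|j|\le L$, and set $W_j(x)$ to zero wherever its modulus exceeds $L$. This preserves independence and the first two properties of a realization. With the truncated field, define an operator on $L^2(\mathbb R^d)$ by
$$\mathbf\Pi^{L}=e^{2i\beta}\lambda^2\,PWQ\ \exp\big[-i\tau\,Q(-e^{-i\beta}\Delta+\lambda W)Q\big]\ QWP.\tag{24}$$

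Expand (24) in its Dyson series, in position space. The free kernels have $L^1$ norm $(\sin\beta)^{-d/2}$. By Hölder's inequality, uniformly in $L$,
$$\big|\mathbb E[W(x_1)QW(x_2)\cdots QW(x_n)]\big|\le(KA\sqrt n)^n.$$
The time integrals supply $\tau^{n-2}/(n-2)!$, so we can let $L\to\infty$ term by term.

In the limit Wick's rule applies, and each $Q$ removes the pairings that do not straddle its gap. Hence $\mathbf\Pi^L$ converges weakly to the multiplier $\Pi_3(e^{-i\beta}\tau,p,\lambda^2e^{2i\beta}\kappa)$.

By (21) and a shift of contour, conjugation by $e^{v\cdot x}$ replaces $p$ by $p+iv$ in this multiplier. Write $\operatorname{Im}q=3m\mathbf n$ with $|\mathbf n|=1$. It suffices to bound $e^{3m\mathbf n\cdot x}\,\mathbf\Pi^Le^{-3m\mathbf n\cdot x}$ uniformly in $L$.

*The weight.* We take the probability space to be a product over $j$. Let $P_j$ average over the $j$-th factor, and let $Q_j=1-P_j$. Then $L^2(\Omega)$ is the orthogonal sum of the spaces
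$$\mathcal H_Y=\operatorname{Ran}\prod_{j\in Y}Q_j\prod_{j\notin Y}P_j,$$
and $Q$ retains those with $Y\ne\emptyset$. Let $\Phi$ act on $L^2(\mathbb R^d)\otimes\mathcal H_Y$ as multiplication by
$$\Phi_Y(x)=m\Big[2\max_{y\in Y\cup\{x\}}\mathbf n\cdot y+2\min_{y\in Y\cup\{x\}}\mathbf n\cdot y-\mathbf n\cdot x\Big].$$
Directly from this formula,
$$\Phi_\emptyset=3m\,\mathbf n\cdot x,\qquad|\nabla\Phi_Y|\le m\ \text{ if }Y\ne\emptyset,\qquad|\Phi_{Y\cup\{j\}}(x)-\Phi_Y(x)|\le2m|x-j|.\tag{25}$$
We conjugate each factor of (24) by $e^\Phi$.

*The kinetic term.* For $Y\ne\emptyset$, the imaginary part of the conjugated quadratic form is at most
$$-\sin\beta\,\big(\|\nabla\psi\|^2-m^2\|\psi\|^2\big)+2m\cos\beta\,\|\nabla\psi\|\,\|\psi\|\le\frac{m^2}{\sin\beta}\|\psi\|^2.$$

*The potential.* The operators $P_jW_jP_j$ and $Q_jW_jQ_j$ commute with $\Phi$. The other two blocks of $W_j$ add $j$ to $Y$ or remove it. At the point $x$, their norms are at most $\|W_j(x)\|_{L^2(\Omega)}$. Therefore
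$$\|e^\Phi We^{-\Phi}-W\|\le KA\,\sup_x\sum_j\big(e^{2m|x-j|}-1\big)e^{-\mu|x-j|}\le KAm.$$
In addition, $\operatorname{Im}W\le K\varepsilon$. By the Lumer–Phillips theorem, the conjugated semigroup on $\operatorname{Ran}Q$ is bounded by the exponential in (23).

By (25), the conjugated end factors $PWQ$ and $QWP$ have norm at most $KA$. This proves (23) for $\ell=3$. For $\ell=1$, omit every $Q$ and take $\Phi=m\,\mathbf n\cdot x$. ∎

### 5.7 The Ward term: proof of Theorem 2(a)

Fix an integer $N\ge1$ and put
$$\xi_s=\sum_{n\le N}\frac{s^n}{n!}(4+D)^n\xi.$$
For $0<\alpha<2\theta$, define
$$S_\ell^{\alpha,\theta}(p,z,g)=ie^{-4i\theta}\int_0^{e^{i\alpha}\infty}e^{izt}\ \Pi_\ell\big(e^{-2i\theta}t,\ e^{i\theta}p,\ g\xi_{i\theta}\big)\,dt.\tag{26}$$
In this subsection $\alpha=\theta$. Let $\eta_N$ be a nonzero scalar multiple of $(4+D)^{N+1}\xi$ with $\|\eta_N\|\le1$. Then (26) is the integral over $\tau>0$, at $\zeta=0$, of
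$$J=ie^{-3i\theta}\,e^{ize^{i\theta}\tau}\ \Pi_\ell\big(e^{-i\theta}\tau,\ e^{i\theta}p,\ g(\xi_{i\theta}+\zeta\eta_N)\big).$$

*Decay in time.* We allow the following complex values of $(p,z)$.

- For $\ell=3$, $(p,z)$ lies within $c\theta$ of $\{(p,E+i\sigma):(p,E)\in\mathcal S,\ 0\le\sigma\le1\}$.
- For $\ell=1$, $|\operatorname{Im}(e^{i\theta}p)|\le c\theta$, and $z$ lies within $c\theta$ of $I+i[0,1]$.

Put $m=|\operatorname{Im}(e^{i\theta}p)|/\ell$. If $c$ and $\theta$ are small, there is $c_1>0$ such that
$$\operatorname{Im}(e^{i\theta}z)-m^2/\sin\theta\ge3c_1\theta.$$
For $\ell=3$ this is where $p^2<9E$ enters: at real $p$ the left side equals $(E-p^2/9)\sin\theta+\sigma\cos\theta$.

Suppose $|\arg g|\le\theta$ and $|\zeta|\le\theta$. Then $e^{i\arg g-2i\theta}(\xi_{i\theta}+\zeta\eta_N)$ is within $K\theta$ of $\xi$. The constant $K$ does not depend on $N$, provided $\theta$ is below some $\theta_N>0$. By Lemmas 1 and 4, there is $g_0>0$, independent of $N$ and $\theta$, such that
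$$|J|\le Ke^{-2c_1\theta\tau}\qquad\text{for }|g|\le2g_0,\ |\arg g|\le\theta.\tag{27}$$

*Derivatives.* Assume $\theta_N\le g_0$, and put $r=\theta/(1+\tau)$. On the disc $|g|\le r$, (21) gives $|J|\le Ke^{K\theta\tau}$. On the radius $[0,r]$ we have (27). In the disc slit along this radius, the harmonic measure of the circle tends to zero as $g/r\to0$. The two-constants theorem therefore gives
$$|J|\le Ke^{-c_1\theta\tau}\qquad\text{for }|g|\le cr.$$
Together with (27), this bound holds within distance $c\theta^2/(1+\tau)$ of $[0,g_0]$. We apply Cauchy's formula and then integrate over $\tau$. Any derivative $\partial^n$ of order $n$ in $(p,z,g)$ satisfies, on the same sets with $c$ halved,
$$|\partial^nS_\ell^{\theta,\theta}|\le K^{n+1}\,n!^2\,\theta^{-3n-1}.\tag{28}$$
One derivative in $\zeta$ costs a further factor $\theta^{-1}$.

*Dependence on $\theta$.* We have
$$(\partial_s-4-D)\xi_s=-\frac{s^N}{N!}(4+D)^{N+1}\xi.$$
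The Ward identity (22) then gives, at $\zeta=0$,
$$\partial_\theta J=i\,\partial_\tau(\tau J)+a_N\,\theta^N\,\partial_\zeta J,\tag{29}$$
where $a_N$ is a constant. The first term integrates to zero by (27). Hence
$$\partial^n\partial_\theta S_\ell^{\theta,\theta}=O(\theta^{N-3n-2}).$$

For $F=\Sigma$, put $F^\theta=S_3^{\theta,\theta}$. For $F=M_h$, put
$$F^\theta=\int_{\mathbb R^d}e^{-id\theta}\,\big(h\,G_0^2\,S_1^{\theta,\theta}\big)(e^{-i\theta}q)\,dq.\tag{30}$$
Since $|e^{-2i\theta}q^2-z|\ge c\theta(1+q^2)$ and $d\le3$, this integral converges and costs at most $\theta^{-2}$. When we differentiate in $\theta$, the rotation of the contour contributes $-i$ times the divergence of $q$ times the integrand. Its flux through a sphere of radius $R$ is $O(R^{d-4})$, so it drops out. In both cases,
$$\partial^n\partial_\theta F^\theta=O(\theta^{N-3n-4}).$$

For fixed $\sigma>0$ and $0\le g\le g_0$, Lemma 4 also gives $|J|\le Ke^{-\sigma\tau/2}$ at the momenta used in $F^\theta$. By dominated convergence and (20), $F^\theta\to F$ as $\theta\to0$. Thus
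$$F=F^{\theta_N}-\int_0^{\theta_N}\partial_\theta F^\theta\,d\theta.$$
The choice $N=3n+4$ bounds $\partial^nF$ uniformly in $\sigma$.

For $\sigma>0$, the resolvent expansion of (18) identifies the Taylor coefficients at $g=0$ with the sums of Feynman graphs. At $\sigma=0$ they are therefore the boundary values of these sums. ∎

### 5.8 Opening the sector: proof of Theorem 1

Under (A), we repeat Section 5.7 with the exact family $\xi_s=e^{4s}\xi(e^s\cdot)$. The last term of (29) is then absent. Hence $F=F^\theta$ for small $\theta$, small $g\ge0$ and $0\le\sigma\le1$. We now continue (26) in $g$ by varying $\alpha$.

*The time contours.* For $F=\Sigma$, condition (9) allows us to choose $\gamma\in(d/4,1)$ with $p^2<9(1-\gamma^2)E$. For $F=M_h$ any $\gamma\in(d/4,1)$ will do, since $m=0$ on the contour (30). Let
$$|\alpha-\theta|\le\gamma\theta,\qquad\beta=2\theta-\alpha.$$
Then $\alpha\beta\ge(1-\gamma^2)\theta^2$. For small $\theta$ it follows that
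$$\operatorname{Im}(e^{i\alpha}z)-m^2/\sin\beta\ge c\theta.$$

To apply Lemma 4 in (26), write
$$g\xi_{i\theta}=|g|\,e^{2i\beta}\kappa_\psi,\qquad\kappa_\psi=e^{i\psi}\,\xi(e^{i\theta}\cdot),\qquad\psi=\arg g+2\alpha.$$

*The realizable phases.* Set $b=\gamma-d/4>0$ and
$$\psi_+=\frac\pi2-b\theta,\qquad\psi_-=-\frac\pi2+(d+b)\theta.$$
Taylor's formula in the norm (6) gives
$$\kappa_{\psi_+}=\big[i\xi-\theta D\xi\big]+b\theta\,\xi+O(\theta^2),$$
$$\kappa_{\psi_-}=\big[-i\xi+\theta(d+D)\xi\big]+b\theta\,\xi+O(\theta^2).$$
By (A), the real part of the first bracket is pointwise nonnegative. The real part of the second has Fourier transform $-\theta\,k\cdot\nabla\hat\xi\ge0$. So both brackets satisfy the hypothesis of Lemma 2. Taking $r=b\theta$ there, we see that $\kappa_{\psi_\pm}$ are realizable for every small $\theta$.

Fix such a $\theta$. From now on, constants may depend on it. Since $\psi_+-\psi_-<\pi$, each $\kappa_\psi$ with $\psi_-\le\psi\le\psi_+$ is a combination of $\kappa_{\psi_\pm}$ with bounded nonnegative coefficients. These kernels thus have realizations with common constants. By Lemma 4, the integrand of (26) is $O(e^{-c\tau})$ whenever $|g|$ is small and $\psi\in[\psi_-,\psi_+]$.

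*The continuation.* For a given $g$, the admissible values of $\alpha$ form an interval. By Cauchy's theorem in $t$, they all give the same integral. The interval is nonempty when
$$\psi_--2(1+\gamma)\theta\le\arg g\le\psi_+-2(1-\gamma)\theta,$$
that is, when
$$|\arg g+\varphi|\le\frac\pi2+b\theta,\qquad\varphi=\frac{(4-d)\theta}2.$$
For $g>0$ the value $\alpha=\theta$ is admissible. So (26) and (30) continue $F$ holomorphically to the interior of this sector.

*The remainder.* Consider a ray in the smaller sector $|\arg g+\varphi|\le\frac\pi2+\frac12b\theta$. One value of $\alpha$ is admissible for all $g$ within angle $\frac12b\theta$ of that ray. The argument leading to (28) therefore applies along the ray, with uniform constants, and gives
$$|\partial_g^nF|\le K^{n+1}n!^2.$$
All derivatives thus extend continuously to the vertex. Taylor's formula proves (10).

We finish with Watson's theorem [18]. It states that if (10) holds in a sector of opening larger than $\pi$, then the Borel transform converges near $0$ and continues along the bisector with at most exponential growth. Its Laplace transform equals $F$ in a small disc through the origin with a diameter on the bisector. This disc contains all small $g>0$, which gives (11). ∎

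### 5.9 Comparison with the Born propagator: proof of Theorem 2(b)

*The Born equation.* On the convex set $\|Y\|_{C^3}\le c$, $\operatorname{Im}Y\ge0$, define
$$\mathcal F(Y)(p)=\int\frac{\hat\xi(p-k)}{b(k)}\,dk,\qquad b(k)=k^2-z-Y(k).$$
Away from the shell, $|b|\ge c$. Near the shell, the radial derivative satisfies $\operatorname{Re}\partial_rb\ge c$. As $\operatorname{Im}b<0$, the function $\log b$ is well defined there and is integrable uniformly in $\sigma$.

With $\mathcal L=(\partial_rb)^{-1}\partial_r$, we have $b^{-1}=\mathcal L\log b$ and $b^{-2}=-\mathcal L^2\log b$. After at most two integrations by parts, $\mathcal F$ and its differential are bounded in $C^3$, uniformly in $\sigma$. Derivatives in $p$ fall on the Schwartz function $\hat\xi$. Also $\operatorname{Im}\mathcal F\ge0$.

So $g\mathcal F$ is a contraction of this set for small $g$. Its fixed point is the solution $\Sigma_B$ meant in (4), and
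$$\Sigma_B=g\Sigma_1+O(g^2),\qquad\Sigma_1=\mathcal F(0).$$

*Low momenta.* Let $|p|\le2\sqrt E$. Part (a) gives $\Sigma=g\Sigma_1+O(g^2)$ as well. Since $\hat\xi\ge0$ and $\hat\xi(0)>0$, for $p$ near the shell we have
$$\operatorname{Im}\Sigma_1(p,z)=\int\frac{\sigma\,\hat\xi(p-k)}{(k^2-E)^2+\sigma^2}\,dk\ge c.$$
Both self-energies are $O(g)$ and have nonnegative imaginary part. Consequently
$$|p^2-z-\Sigma|,\ \ |p^2-z-\Sigma_B|\ \ge\ c\,(|p^2-E|+\sigma+g).\tag{31}$$
The identity $\bar G-C=\bar G\,(\Sigma-\Sigma_B)\,C$ now proves (12).

*High momenta.* For $|p|\ge2\sqrt E$, both $C$ and $G_0$ are bounded, so it remains to bound $T$. If $\sigma\ge\lambda$, then (18) gives $|T|\le K\lambda$.

If $\sigma\le\lambda$, introduce the vectors
$$\phi_\pm=\big((p+\mathsf P)^2-E\mp i\lambda\big)^{-1}V.$$
They lie in the first chaos and satisfy
$$\|\phi_\pm\|^2=\lambda^{-1}\operatorname{Im}\Sigma_1(p,E+i\lambda)\le K/\lambda.$$
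Define $r_\pm$ by
$$V=(H(p)-z)\phi_++r_+=(H(p)-\bar z)\phi_-+r_-.$$
Then $r_\pm=\mp i(\lambda-\sigma)\phi_\pm-\lambda V\phi_\pm$, so $\|r_\pm\|\le K\lambda^{1/2}$. Therefore
$$T/g=\langle V,\phi_+\rangle+\langle\phi_-,r_+\rangle+\langle r_-,(H(p)-z)^{-1}r_+\rangle=O\big(\lambda^{-1/2}+\lambda/\sigma\big).$$
Together with (12), this proves (13). ∎
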